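\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thmi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\TT}{\mathbb T}
\newcommand{\St}{\mathbb S}
\newcommand{\bS}{\mathbf S}
\newcommand{\cA}{\mathcal A}
\newcommand{\DB}{\mathbb D\partial}
\newcommand{\hX}{\widehat X}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Boundary complexes of wild character varieties]
{Dual boundary complexes of wild character varieties:\\
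a uniform approach via folded galleries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected complex reductive group. The wild character varieties
of $G$ parametrize the monodromy and Stokes data of meromorphic
$G$-connections on a compact Riemann surface. The homotopy type conjecture of
Katzarkov, Noll, Pandit, and Simpson predicts that the dual boundary complex of
such a variety is a sphere. We prove this for generic formal monodromy, with no
restriction on the group, the genus, or the irregular types, which may be
ramified and may have several levels. The proof is type-free. It encodes Stokes
data as galleries in the building of $G$ and folds these galleries to obtain a
stable cell decomposition of a torus bundle over the character stack.
\end{abstract}

\maketitle

\section{Introduction}

A linear differential equation with regular singularities on a Riemann surface
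is determined by its monodromy. At an irregular singularity one must also record
the Stokes matrices and the formal monodromy. For a reductive structure group,
the moduli spaces of these data were constructed by Boalch \cite{Bo1}, and in
the ramified case by Boalch and Yamakawa \cite{BY}. They are called \emph{wild
character varieties}. They include the character varieties of punctured surfaces
and the cubic surfaces attached to the Painlev\'e equations.

These varieties are affine, whereas the moduli spaces of Higgs bundles which
correspond to them under nonabelian Hodge theory \cite{BB} are fibered in
compact tori over the Hitchin base. This paper concerns the trace which that
fibration is expected to leave on the compactifications of a character variety.

\subsection{History of the problem}

Let $X$ be an irreducible complex variety. Resolve its singularities, and
compactify the resolution by a simple normal crossings divisor $D$. The
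\emph{dual boundary complex} $\DB X$ has one $k$-simplex for each component of
an intersection of $k+1$ components of $D$. Its homotopy type does not depend on
the choices \cite{Pa,dFKX}. The geometric $P=W$ conjecture compares this complex
with the sphere at infinity in the Hitchin base, and its first assertion is the
following.

\begin{conjecture}[Homotopy type conjecture \cite{KNPS,Si}]\label{conj}
The dual boundary complex of a character variety of dimension $d$ is homotopy
equivalent to $S^{d-1}$.
\end{conjecture}

The first evidence came from rank two. Komyo \cite{Ko} treated the sphere with
five punctures, and Simpson \cite{Si} the sphere with any number of punctures.
Mauri, Mazzon, and Stevenson \cite{MMS} treated $\mathrm{GL}_n$ and
$\mathrm{SL}_n$ on a closed surface of genus one. For $\mathrm{GL}_n$ on a
punctured surface, with generic semisimple monodromies of which one is regular,
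Mellit \cite{Me} decomposed a vector bundle over the character variety into
products of tori and affine spaces. Su \cite{Su2} refined this decomposition and
proved Conjecture~\ref{conj} for those varieties. His theorem is the closest
predecessor of ours.

Less is known when irregular singularities are present. Szab\'o \cite{Sz} and
N\'emethi and Szab\'o \cite{NS} settled the Painlev\'e cases. Su \cite{Su1}
treated $\mathrm{GL}_n$ on the sphere with a single singular point whose Stokes
link is a knot. To our knowledge the conjecture has remained open for general
wild character varieties of $\mathrm{GL}_n$, and for general reductive groups
it has remained open even on a surface with tame punctures.

\subsection{Key ideas in this approach}

We use the labeled folded galleries of Deodhar \cite{De} and of Parkinson, Ram,
and C.~Schwer \cite{PRS}, in which a fold carries a parameter in $\Gm$ and a
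positive crossing carries a parameter in $\A^1$. In a closed gallery the number
of folds plus twice the number of positive crossings is the length; compare the
count for closed alcove walks in \cite[Section 4.3]{MST}. This identity will
force every cell which is not open to have a surplus factor $\A^1$, and such
cells are invisible to the cohomology of the boundary complex.

The idea of decomposing character varieties in this way is Mellit's, as is the
substitution which we use for the handles. We follow Su in combining an integral
motivic computation with an abelian fundamental group. Three further ingredients
are needed here. We turn Stokes data with arbitrary levels and ramification into
galleries. We replace the Seifert surfaces of \cite{Me}, which are special to
type $A$, by an argument with Levi subgroups. Finally, we deal with quotient
singularities. These occur outside type $A$ however generic the eigenvalues are,
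for instance at representations in
$\mathrm{SL}_2\times\mathrm{SL}_2\subset\mathrm{Sp}_4$. We therefore compute on
a smooth variety with a torus action and then descend to the quotient.

\subsection{Summary of main results}

Fix a connected complex reductive group $G$, of semisimple rank $r$ and with $N$
positive roots. Fix a compact Riemann surface of genus $g\geq0$ with $p\geq1$
marked points, and an arbitrary irregular type at each point.

\begin{thmi}\label{main}
Let $X$ be the wild character variety with admissible formal monodromies
$n_1,\dots,n_p$. Assume that this tuple is generic and that at least one $n_j$
is regular. Then $X$ has pure dimension $d$, given by \eqref{eq:d}, and every
connected component $X_0$ of $X$ satisfies
\[ \DB X_0\simeq S^{d-1}. \]
\end{thmi}

The hypotheses are given in Definitions~\ref{def:adm} and~\ref{def:gen}. For
any irregular types they hold on a dense open set of formal monodromies, subject
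to the necessary condition $n_1\cdots n_p\in[G,G]$. For tame punctures and
$G=\mathrm{GL}_n$ they are the hypotheses of \cite{Su2}. We do not treat
nongeneric tuples or tuples with no regular member, and we do not address the
part of the geometric $P=W$ conjecture which concerns the Hitchin map itself.

Theorem~\ref{main} is deduced from a structural result. Call a finite partition
of a variety into locally closed pieces \emph{filtrable} if the pieces can be
ordered so that each initial union is closed.

\begin{thmi}\label{cells}
Under the hypotheses of Theorem~\ref{main}, the variety $X$ is the quotient of a
smooth affine variety $\hX$ of pure dimension $d+r$ by an $r$-dimensional torus
acting with finite stabilizers. Moreover, $\hX\times\A^N$ has a filtrable
partition into cells of the form
\[ \Gm^{\,d+r-2c}\times\A^{N+c},\qquad c\geq0. \]
\end{thmi}

\subsection{Outline of proof and organization of the paper}

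Section~\ref{sec:prelim} contains the definitions and the results which we
quote. In Section~\ref{sec:stokes} we attach a sequence of flags to the Stokes
data at a point, and use it to prove that $\hX$ is smooth. In
Section~\ref{sec:gal} we write each factor of the monodromy relation as a
gallery. Folding the concatenation of these galleries proves
Theorem~\ref{cells} in Section~\ref{sec:cells}. We prove Theorem~\ref{main} in
Section~\ref{sec:sphere}.

\section{Preliminaries on wild character varieties and boundary complexes}
\label{sec:prelim}

Fix a maximal torus $T\subset G$, with Lie algebra $\mathfrak t$ and Weyl group
$W$, and a nondegenerate invariant form on $\mathfrak g$. A dot denotes a lift
from $W$ to $N_G(T)$. If $V$ is the unipotent radical of a parabolic subgroup
containing $T$, then $V^-$ is the opposite radical. We write
$[a,b]=aba^{-1}b^{-1}$.

\subsection{Irregular types and Stokes groups}

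An \emph{irregular type} is a sum $Q=\sum_{i=1}^e A_iz^{-k_i}$, with
$A_i\in\mathfrak t$ and rational exponents $k_1>\dots>k_e>0$, for which
\[
H(\partial)=\{n\in G\mid \Ad(n)A_i=\exp(-2\pi\sqrt{-1}\,k_i)A_i
\text{ for all } i\}
\]
is nonempty. The tame case is $e=0$. Let $G_i$ be the centralizer of
$A_1,\dots,A_i$, and put $G_0=G$ and $H=G_e$. A root $\alpha$ has \emph{level}
$i$ if it is a root of $G_{i-1}$ but not of $G_i$. We then set
\[ q_\alpha(\theta)=\alpha(A_i)\exp(-\sqrt{-1}\,k_i\theta),\qquad \theta\in\R. \]
Let $\St^i_\theta$ be the unipotent group whose roots are those of level $i$
with $q_\alpha(\theta)\in\R_{<0}$. The \emph{Stokes group} $\St_\theta$ is the
product $\St^1_\theta\cdots\St^e_\theta$, and $\theta$ is \emph{singular} if
$\St_\theta\neq1$. We choose the coordinate $z$ so that $0$ is not singular. Let
$\bS$ be the Cartesian product of the groups $\St_\theta$ for $0<\theta<2\pi$.

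\begin{definition}\label{def:adm}
An element $n\in H(\partial)\cap N_G(T)$ is \emph{admissible} if $H$ has a
parabolic subgroup $LV_H$, with Levi factor $L\supset T$, such that $n$
normalizes $V_H$, $n$ centralizes $[L,L]$, and $K:=Z_H(n)$ is contained in $L$.
It is \emph{regular} if this holds with $L=T$.
\end{definition}

The $H$-conjugates of regular elements contain a dense open subset of
$H(\partial)$; see the discussion of strongly regular elements in
\cite[Section 3.3]{KS}. If the $k_i$ are integers, then $H(\partial)=H$, and
$n\in T$ is admissible whenever $Z_H(n)$ is a Levi subgroup. For
$\mathrm{GL}_n$ this is automatic.

For admissible $n$ we have $K=[L,L](T\cap K)$. Thus $K$ is reductive, with
maximal torus $(T\cap K)^\circ$. The $L$-conjugacy class of $n$ is $T_nn$, where
$T_n=\{[t,n]\mid t\in T\}$ is a subtorus of $T$.

\subsection{Wild character varieties}

Let $K$ act on $G\times\bS$ by $k\cdot(C,S)=(Ck^{-1},kSk^{-1})$. The quotient
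$\cA=(G\times\bS)/K$ is a smooth affine $G$-variety. Its \emph{monodromy map}
\[ \mu\colon\cA\to G,\qquad (C,S)\mapsto C\Big(\prod_\theta S_\theta\Big)nC^{-1}, \]
where the product is in increasing order of $\theta$, is $G$-equivariant. Given
such data $(\cA_j,\mu_j)$ at each marked point, let
$R\subset G^{2g}\times\cA_1\times\dots\times\cA_p$ be defined by
\begin{equation}\label{eq:rel}
[a_1,b_1]\cdots[a_g,b_g]\,\mu_1\cdots\mu_p=1.
\end{equation}
The \emph{wild character variety} is the affine quotient $X=R/\!/G$. Up to
inverting the generators, this is the variety of \cite{Bo1,BY} with formal
monodromies in the classes of the $n_j$. Put
\begin{equation}\label{eq:d}
d=2g\dim G+\sum_{j=1}^p\dim\cA_j-2\dim[G,G].
\end{equation}

\begin{definition}\label{def:gen}
The tuple $(n_j)$ is \emph{generic} if $n_1\cdots n_p\in[G,G]$, and if there is
no proper Levi subgroup $M\supset T$ containing $N_G(T)$-conjugates $n'_j$ of
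the $n_j$ with $n'_1\cdots n'_p\in[M,M]$.
\end{definition}

From now on the hypotheses of Theorem~\ref{main} are in force, and the points
are numbered so that $n_p$ is regular. Then $K_p\subset T$, so $C_p$ defines an
equivariant map $R\to G/T$. Let $\hX$ be its fiber over the base point. This is
an affine $T$-variety, and
\begin{equation}\label{eq:hat}
R=G\times^T\hX,\qquad X=\hX/\!/T.
\end{equation}

\subsection{Weights, destackification, and a Lefschetz theorem}

We will quote three results. The first is obtained by applying $H^j(-;\Z)$ to
the weight complex of a variety and taking cohomology in degree $i$.

\begin{thm}[Gillet and Soul\'e \cite{GS}]\label{thm:GS}
There are abelian groups $E^{i,j}(Y)$, defined for all complex varieties $Y$ and
zero for $j<0$, with the following properties.
\begin{enumerate}
\item For closed $Z\subset Y$ there is a long exact sequence
\[ \cdots\to E^{i,j}(Y\setminus Z)\to E^{i,j}(Y)\to E^{i,j}(Z)
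\to E^{i+1,j}(Y\setminus Z)\to\cdots. \]
\item $E^{i,j}(Y\times\A^1)\cong E^{i,j-2}(Y)$.
\item If $Y$ is smooth and connected, then
$E^{i,0}(Y)\cong\widetilde H^{i-1}(\DB Y;\Z)$.
\end{enumerate}
\end{thm}

\begin{thm}[Bergh \cite{Be}]\label{thm:Be}
Let $\mathcal Y$ be a smooth separated complex Deligne--Mumford stack of finite
type, with abelian stabilizers and a simple normal crossings divisor. There is a
sequence of blow-ups in smooth centers having normal crossings with the current
divisor, and of root constructions along its components, after which the coarse
space is smooth and the image of the divisor has simple normal crossings. Here
each exceptional divisor is added to the current divisor.
\end{thm}

The third is a special case of the Lefschetz theorem with large fibers.

\begin{thm}[{Goresky and MacPherson \cite[Part II, Section 1.1]{GM}}]
\label{thm:GM}
Let $Y$ be smooth and connected of dimension $d+r$, and let $\pi\colon Y\to\A^m$
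be a morphism whose nonempty fibers have dimension $r$. If $\Omega$ is the
complement of a sufficiently large ball, then
$\pi_i(\pi^{-1}(\Omega))\to\pi_i(Y)$ is an isomorphism for $i<d-1$.
\end{thm}

\section{Stokes data and sequences of flags}\label{sec:stokes}

In Sections~\ref{sec:levels} and~\ref{sec:split} we work at one marked point.
The results there are a form of the classical equivalence between Stokes
matrices and Stokes filtrations, for which see \cite{Bo2}. We prove them in the
generality that we need, and apply them to $\hX$ in Section~\ref{sec:smooth}.

\subsection{Ordering the Stokes factors by level}\label{sec:levels}

Suppose that $\St^i_\theta=1$. The roots of level $i$ with
$\operatorname{Im}q_\alpha(\theta)<0$ are the roots of the radical $V^i(\theta)$
of a parabolic subgroup $P^i(\theta)\subset G_{i-1}$ with Levi factor $G_i$.
Since each $q_\alpha$ rotates clockwise with speed $k_i$, we have:
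\begin{enumerate}
\item[(a)] $\St^i_\theta=V^i(\theta-\epsilon)\cap V^i(\theta+\epsilon)^-$ for
small $\epsilon>0$, and $G_i$ normalizes this group.
\item[(b)] $P^i(\theta)$ is opposite to $P^i(\theta+\pi/k_i)$, and contains
$\St^i_{\theta'}$ for $\theta<\theta'<\theta+\pi/k_i$.
\item[(c)] Conjugation by any element of $G_in$ sends $P^i(\theta)$ to
$P^i(\theta+2\pi)$ and $\St^i_\theta$ to $\St^i_{\theta+2\pi}$.
\end{enumerate}

By (a), a factor of level $i'>i$ can be moved past a factor of level $i$ at the
cost of conjugating the latter. After a triangular $H$-equivariant change of
coordinates on $\bS$, we may therefore write
\[ \bS=\St_1\times\dots\times\St_m,\qquad \mu(C,S)=CS_1\cdots S_mnC^{-1}, \]
where the list $\St_1,\dots,\St_m$ contains first the groups of level $1$ in
increasing order of $\theta$, then those of level $2$, and so on.

Consider the parabolic subgroups $LV_HV^e(\theta_e)\cdots V^1(\theta_1)$ of $G$.
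Start with all $\theta_i=0$, increase $\theta_1$ to $2\pi$, then increase
$\theta_2$ to $2\pi$, and continue in this way. We obtain parabolic subgroups
$P_j=LV_j$, for $0\leq j\leq m$, such that
\begin{equation}\label{eq:chain}
\St_j=V_{j-1}\cap V_j^-,\qquad V_m=nV_0n^{-1}.
\end{equation}
The \emph{flags} of $(C,S)$ are the points $CS_1\cdots S_jP_j\in G/P_j$.

\subsection{Recovering the Stokes data from the flags}\label{sec:split}

\begin{lemma}\label{lem:inj}
A point of $\cA$ is determined by its monodromy and its flags.
\end{lemma}

\begin{proof}
Let $(C,S)$ and $(C',S')$ have the same monodromy and flags, and put
$\eta=C^{-1}C'$. We show by induction on $i$ that $\eta\in G_i$, and that
$S'_j=\eta^{-1}S_j\eta$ for all factors of level at most $i$. For $i=e$ the
equality of the monodromies then gives $\eta\in Z_H(n)=K$, as required.

Assume the claim for $i-1$. If no root has level $i$, there is nothing to prove.
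Otherwise, for the rest of this proof, write $S_1,\dots,S_s$ for the factors of
level $i$, and $P^i_j$, $j\in\Z$, for the successive values of $P^i(\theta)$,
with $P^i_0=P^i(0)$. Let $h\in G_in$ be the product of the later factors and
$n$, and define $h'$ in the same way. Using (c), extend the factors to all
$j\in\Z$ by $S_{j+s}=hS_jh^{-1}$ and $S'_{j+s}=h'S'_jh'^{-1}$. Define
$\eta_j\in G_{i-1}$ by
\begin{equation}\label{eq:eta}
\eta_0=\eta,\qquad \eta_j=S_j^{-1}\eta_{j-1}S'_j.
\end{equation}

After the earlier levels are canceled, equality of the flags gives
$\eta_j\in P^i_j$ for $0\leq j\leq s$. Equality of the monodromies gives
$\eta_s=h\eta_0h'^{-1}$, and so $\eta_{j+s}=h\eta_jh'^{-1}$ for all $j$. Since
$hh'^{-1}\in G_i$, it follows from (c) that $\eta_j\in P^i_j$ for all $j\in\Z$.

Fix $j$. By (b) there is $j'<j$ such that $P^i_{j'}$ is opposite to $P^i_j$ and
contains $S_l$ and $S'_l$ for $j'<l\leq j$. By \eqref{eq:eta} we get
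$\eta_j\in P^i_{j'}\cap P^i_j=G_i$. The group $G_i$ normalizes each Stokes group
of level $i$ and meets it trivially. Hence \eqref{eq:eta} forces
$\eta_j=\eta_{j-1}$ and $S'_j=\eta^{-1}S_j\eta$.
\end{proof}

By \eqref{eq:chain}, multiplication
$\St_j\times(V_{j-1}\cap V_j)\to V_{j-1}$ is an isomorphism of varieties. Given
$v\in V_0$, $S\in\bS$, and $\tau\in T_n$, we can therefore define
$S'_j\in\St_j$ and $v_j\in V_{j-1}\cap V_j$ by $v_0=v$ and
$v_{j-1}S_j=S'_jv_j$. With $v'=(\tau n)^{-1}v_m(\tau n)v^{-1}\in V_0$ we have
\begin{equation}\label{eq:split}
vS_1\cdots S_m\tau nv^{-1}=S'_1\cdots S'_m\tau nv'.
\end{equation}
The next proof uses injectivity in the way that He and Lusztig do in \cite{HL}.

\begin{corollary}\label{cor:split}
The map $(v,S,\tau)\mapsto(v',S',\tau)$ is an automorphism of
$V_0\times\bS\times T_n$.
\end{corollary}

\begin{proof}
The element $\tau n$ is $T$-conjugate to $n$, so it is admissible with the same
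$L$ and $V_H$. The image of $(v,S,\tau)$ determines the monodromy and the flags
of $(v,S)$ for this formal monodromy. By Lemma~\ref{lem:inj} it determines
$(v,S)$ up to an element of $Z_H(\tau n)\cap V_0\subset L\cap V_0=1$. An
injective endomorphism of a smooth complex variety is an automorphism, by the
Ax--Grothendieck theorem and Zariski's main theorem.
\end{proof}

\subsection{Stabilizers and smoothness}\label{sec:smooth}

We will use the following observation twice.

\begin{lemma}\label{lem:comm}
Let $a$ and $b$ belong to a group acting on a set. If $aba^{-1}\xi=\xi$ and
$a^{-1}\xi=[a,b]^{-1}\xi$, then $a$ and $b$ fix $\xi$.
\end{lemma}

\begin{proof}
Since $[a,b]^{-1}=b(aba^{-1})^{-1}$, we have $a^{-1}\xi=b\xi$. The first
hypothesis says that $b$ fixes this element. Hence $b\xi=\xi$, and so
$a^{-1}\xi=\xi$.
\end{proof}

\begin{prop}\label{prop:smooth}
The variety $\hX$ is smooth of pure dimension $d+r$, and $T/Z(G)$ acts on it
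with finite stabilizers.
\end{prop}

\begin{proof}
Let $Z$ be the identity component of the stabilizer in $T$ of a point of $\hX$,
and let $M=Z_G(Z)$. Then $a_i,b_i\in M$. At the $j$th marked point, the torus
$C_j^{-1}ZC_j$ lies in $K_j$ and commutes with the Stokes factors. Changing the
representative, we may assume that it lies in $T$. Then $T$ and $C_jTC_j^{-1}$
are maximal tori of $M$, so $C_j\in M\dot x_j$ for some $x_j\in W$. Conjugation
by $\dot x_j$ sends $n_j$ to an element $n'_j\in M$. It sends the Stokes factors
to unipotent elements of $M$, and these lie in $[M,M]$. Now \eqref{eq:rel} gives
$n'_1\cdots n'_p\in[M,M]$. By genericity $M=G$, so $Z$ is central. By
\eqref{eq:hat}, the stabilizer in $G$ of every point of $R$ has central identity
component.

The left side of \eqref{eq:rel} is a map to $[G,G]$. We claim that it is a
submersion along $R$. Let $\xi\in\mathfrak g$ be orthogonal to the image of its
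right-trivialized differential. It suffices to show that $\exp(t\xi)$ fixes the
given point, since then $\xi$ is central. We treat the factors from left to
right. At each stage $\xi$ is fixed by the preceding factors, so it is
orthogonal to the image of the differential of the current factor.

For a commutator this image is the sum of the images of $1-\Ad(aba^{-1})$ and
$\Ad(a)-\Ad([a,b])$. Lemma~\ref{lem:comm} shows that $a$ and $b$ fix $\xi$.

For a marked point we may conjugate so that $C=1$. Varying $C$ shows that the
monodromy fixes $\xi$. By Corollary~\ref{cor:split}, we may also vary the
factors of $S_1\cdots S_mnv'$ independently, starting from $v'=1$. Put
$\xi_j=\Ad(S_1\cdots S_j)^{-1}\xi$. Then $\xi_j\perp\operatorname{Lie}\St_j$,
and $\xi_m\in(\operatorname{Lie}V_m)^\perp=\operatorname{Lie}P_m$. Suppose that
$\xi_j\in\operatorname{Lie}P_j$. Then $\xi_j$ is orthogonal to
$\operatorname{Lie}V_j+\operatorname{Lie}\St_j\supset\operatorname{Lie}V_{j-1}$.
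Hence $\xi_j$, and with it $\xi_{j-1}=\Ad(S_j)\xi_j$, lies in
$\operatorname{Lie}P_{j-1}$. Thus $\exp(t\xi)$ fixes the monodromy and all the
flags, and by Lemma~\ref{lem:inj} it fixes the point of $\cA$.

So $R$ is smooth of pure dimension $d+\dim[G,G]=d+r+2N$. The result follows from
\eqref{eq:hat}.
\end{proof}

\section{Gallery charts and folded galleries}\label{sec:gal}

We now fix the Borel subgroup $B=TU$ to be the group $P_0$ attached to the last
marked point. For $w\in W$ put $U_w=U\cap wU^-w^{-1}$. This group parametrizes
the chambers at Weyl distance $w$ from $B$ in the building of $G$.

\subsection{Gallery charts}

\begin{definition}
A \emph{gallery chart} is a morphism
$f\colon\TT\times U_{w_1}\times\dots\times U_{w_m}\times\A^k\to G$ of the form
\[ f(t,y,z)=y_1\nu_1(t)\,y_2\nu_2(t)\cdots y_m\nu_m(t)\cdot u(t,y,z). \]
Here $\TT$ is a torus, $\nu_i(t)=\phi_i(t)\dot w_i$ for a homomorphism
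$\phi_i\colon\TT\to T$, and $u$ is any morphism to $U$. The \emph{core} of the
chart is $\nu_1(t)\cdots\nu_m(t)$, and its \emph{weight} is
$\dim\TT+\sum\ell(w_i)+2k$. A morphism $P\to G$ is \emph{paved in weight
$\omega$} if $P$ has a filtrable partition whose pieces are isomorphic over $G$
to gallery charts of weight $\omega$.
\end{definition}

\begin{lemma}\label{lem:prod}
The pointwise product of two gallery charts is isomorphic to a gallery chart.
The weights add and the cores multiply.
\end{lemma}

\begin{proof}
We must move the factor $u$ of the first chart through the second chart. For
$y\in U_w$ and $\nu\in T\dot w$ there are unique $y'\in U_w$ and $u'\in U$ with
$uy\nu=y'\nu u'$. The map $y\mapsto y'$ is the action of $u$ on the Schubert
cell of $w$, so it is an automorphism depending algebraically on $u$. Repeating
this step gives a triangular change of coordinates.
\end{proof}

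\subsection{Charts for the handles and the marked points}

\begin{prop}\label{prop:handle}
The commutator map $G^2\to G$ is paved in weight $2\dim G$. The pieces are
$BxB\times ByB$ for $x,y\in W$. Their cores are $[\bar a,\bar b]$, with
$\bar a$ ranging over $T\dot x$ and $\bar b$ over $T\dot y$.
\end{prop}

\begin{proof}
Write $a=u_1\bar au_2$ and $b=u_3\bar bu_4$ with $u_i\in U$. Put
$(\nu_1,\dots,\nu_4)=(\bar a,\bar b,\bar a^{-1},\bar b^{-1})$ and
\[ (c_1,c_2,c_3,c_4)=(u_1,\ u_2u_3,\ u_4u_2^{-1},\ u_1^{-1}u_4^{-1}). \]
The $c_i$ are coordinates on $U^4$, and
$[a,b]=c_1\nu_1c_2\nu_2c_3\nu_3c_4\nu_4u_3^{-1}$.

The group $\Gamma=\prod_i(U\cap\nu_iU\nu_i^{-1})$ acts on $U^4$ on the right, by
$c_1\mapsto c_1\gamma_1$ and
$c_i\mapsto\nu_{i-1}^{-1}\gamma_{i-1}^{-1}\nu_{i-1}c_i\gamma_i$ for $i>1$. This
action is free and preserves the coset $c_1\nu_1\cdots c_4\nu_4U$. Normalizing
$c_1,\dots,c_4$ in turn shows that each orbit meets
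$\Sigma=U_x\times U_y\times U_{x^{-1}}\times U_{y^{-1}}$ exactly once.

Two points of $U^4$ give the same pair $(a,b)$ precisely when they differ by the
subgroup defined by $\gamma_3=\bar a^{-1}\gamma_1\bar a$ and
$\gamma_4=\bar b^{-1}\gamma_2\bar b$. The subgroup
$\Gamma''=\{\gamma_1=\gamma_2=1\}$ is a complement to it. We obtain a bijective
morphism of smooth varieties, hence an isomorphism,
\[ T\dot x\times T\dot y\times\Sigma\times\Gamma''\longrightarrow BxB\times ByB. \]
In these coordinates the commutator is a gallery chart. With
$l=\ell(x)+\ell(y)$, its weight is $2\dim T+2l+2(2N-l)=2\dim G$.
\end{proof}

\begin{prop}\label{prop:point}
At each marked point, the monodromy map $\cA\to G$ is paved in weight
$\dim\cA$. Each core has the form $\tau n'$, where $n'$ is an
$N_G(T)$-conjugate of $n$ and $\tau$ ranges over $T_{n'}$.
\end{prop}

\begin{proof}
Partition $\cA$ according to the Bruhat cell $B\dot xP_0$ containing $C$.
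Conjugating $Q$, $n$, $L$, and $V_H$ by $\dot x$, we may assume $x=1$. Then
$C=yvl$ uniquely, with $y\in U\cap V_0^-$, $v\in V_0$, and $l\in L$. Since $L$
normalizes the Stokes groups, the map $(l,S)\mapsto(lSl^{-1},lnl^{-1})$
identifies $(L\times\bS)/K$ with $\bS\times T_nn$. So our piece is
$(U\cap V_0^-)\times V_0\times\bS\times T_n$.

Apply Corollary~\ref{cor:split}, and factor $v'=y'z$ with $y'\in V_0\cap U^-$
and $z\in V_0\cap U$. By \eqref{eq:split} the monodromy becomes
\begin{equation}\label{eq:mon}
y\,S'_1\cdots S'_m\,\tau n\,y'\cdot(zy^{-1}),\qquad zy^{-1}\in U.
\end{equation}
Choose $\dot w_j$ with $(B\cap L)V_j=\dot w_jB\dot w_j^{-1}$. Since $n$
centralizes $[L,L]$, equation \eqref{eq:chain} gives
$\dot w_m^{-1}n\dot w_0\in T$. The part of \eqref{eq:mon} before the last factor
equals
\[
y\dot w_0\cdot\prod_{j=1}^m(\dot w_{j-1}^{-1}S'_j\dot w_{j-1})
(\dot w_{j-1}^{-1}\dot w_j)\cdot(\dot w_m^{-1}\tau n\dot w_0)
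\cdot(\dot w_0^{-1}y'\dot w_0)\dot w_0^{-1}.
\]
By \eqref{eq:chain}, each unipotent factor here ranges over the group $U_w$ of
the Weyl group element which follows it. So \eqref{eq:mon} is a gallery chart
with core $\tau n$. The groups $U\cap V_0^-$ and $V_0\cap U^-$ have equal
dimension, so the weight is $\dim T_n+\dim\bS+2\dim V_0=\dim\cA$.
\end{proof}

\subsection{Folding a chart}

A \emph{positively folded gallery} of type $(s_1,\dots,s_\ell)$, where the $s_i$
are simple reflections, is a sequence $1=x_0,x_1,\dots,x_\ell$ in $W$ with steps
of two kinds. At a \emph{crossing}, $x_i=x_{i-1}s_i$; it is \emph{positive} if
the length increases. At a \emph{fold}, $x_i=x_{i-1}$ and
$x_{i-1}s_i<x_{i-1}$. The \emph{root of the fold} is $x_{i-1}\alpha_i$, where
$\alpha_i$ is the simple root of $s_i$. The gallery is \emph{closed} if
$x_\ell=1$. It then has equally many positive and negative crossings. So if it
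has $F$ folds and $P$ positive crossings, then
\begin{equation}\label{eq:count}
\ell=F+2P.
\end{equation}
For a root $\beta$, let $G_\beta$ be generated by the root groups of $\pm\beta$.

\begin{lemma}\label{lem:fold}
Let $f$ be a gallery chart of weight $\omega$, with torus $\TT$ and core $\nu$.
Then $f^{-1}(U)$ has a filtrable partition indexed by closed positively folded
galleries of a fixed type. The piece of a gallery with $F$ folds is
$\delta^{-1}(1)\times\A^b$, where:
\begin{enumerate}
\item $\delta\colon\TT\times\Gm^F\to T$ is a translate of a homomorphism, and
$\dim\TT+F+2b=\omega$;
\item on the factor $\Gm$ of a fold with root $\beta$, this homomorphism is
$\beta^\vee$;
\item $\delta(t,\zeta)\nu(t)^{-1}$ lies in the group generated by the $G_\beta$,
for $\beta$ the roots of the folds.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $e_\alpha\colon\A^1\to G$ for the root groups. Choose reduced words for
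the $w_i$, and move all elements of $T$ to the left by rescaling coordinates.
The chart becomes
\[ \phi(t)\,e_{\alpha_1}(y_1)\dot s_1\cdots e_{\alpha_\ell}(y_\ell)\dot s_\ell\cdot u,
\qquad \nu(t)=\phi(t)\dot s_1\cdots\dot s_\ell, \]
where $\phi\colon\TT\to T$ is a translate of a homomorphism. The lifts are
chosen so that
\begin{equation}\label{eq:sl2}
e_\alpha(\zeta)\dot s_\alpha
=e_{-\alpha}(\zeta^{-1})\,\alpha^\vee(\zeta)\,e_\alpha(-\zeta^{-1})
\qquad(\zeta\neq0).
\end{equation}

We partition the parameters inductively. Suppose that on the current piece the
product through $\dot s_{i-1}$ equals $u'\delta_{i-1}u''$, where $u'$ and $u''$
are morphisms to $U$ and $\delta_{i-1}\in T\dot x_{i-1}$. Initially
$\delta_0=\phi(t)$. We have
$u''e_{\alpha_i}(y_i)\dot s_i\in e_{\alpha_i}(\zeta)\dot s_iU$, where $\zeta$
differs from $y_i$ by a function of the earlier parameters. Use $\zeta$ as the
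new coordinate.

If $x_{i-1}\alpha_i>0$, then $\delta_i=\delta_{i-1}\dot s_i$ for every
$\zeta\in\A^1$. This is a positive crossing. If $x_{i-1}\alpha_i<0$, the closed
subset $\zeta=0$ gives a negative crossing, with
$\delta_i=\delta_{i-1}\dot s_i$. On its complement, \eqref{eq:sl2} gives a fold,
with $\delta_i=\delta_{i-1}\alpha_i^\vee(\zeta)$.

The whole product lies in $U$ if and only if the gallery is closed and
$\delta:=\delta_\ell$ equals $1$. This gives the pieces, with $b=P+k$. Now (1)
follows from \eqref{eq:count}, and (2) is clear. For (3), replace $\dot s_i$ by
$\alpha_i^\vee(\zeta)$ in $\nu(t)$ at each fold, from left to right. Each
replacement multiplies the product on the left by
$\delta_{i-1}\alpha_i^\vee(\zeta)\dot s_i^{-1}\delta_{i-1}^{-1}\in G_\beta$.
\end{proof}

\section{The cell decomposition}\label{sec:cells}

In this section we prove Theorem~\ref{cells}. We first use the regular marked
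point to relax equation \eqref{eq:rel} to a condition of membership in $U$. We
then use genericity to find the dimensions of the tori in
Lemma~\ref{lem:fold}.

\subsection{Relaxing the monodromy relation}

\begin{prop}\label{prop:relax}
There is a morphism $f\colon P\to G$, paved in weight $d+2r+2N$, such that
$f^{-1}(U)\cong\hX\times U$. Its charts have cores
\begin{equation}\label{eq:core}
\nu=[\bar a_1,\bar b_1]\cdots[\bar a_g,\bar b_g]\,\tau_1n'_1\cdots\tau_pn'_p,
\end{equation}
with independent parameters as in Propositions~\ref{prop:handle}
and~\ref{prop:point}.
\end{prop}

\begin{proof}
Let $\Xi=G^{2g}\times\cA_1\times\dots\times\cA_{p-1}$, and let
$\psi\colon\Xi\to G$ be the product of the corresponding factors of
\eqref{eq:rel}. Omit the index $p$ from the data at the last point, so that
$V_0=U$. Put $P=\Xi\times\bS\times T_n$ and
$f(\xi,S,\tau)=\psi(\xi)S_1\cdots S_m\tau n$. Then $\hX=f^{-1}(1)$.

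Since $\psi$ is equivariant, acting on $\xi$ by $v\in U$ identifies
$\hX\times U$ with the subvariety of $P\times U$ defined by
$\psi(\xi)vS_1\cdots S_m\tau nv^{-1}=1$. In the coordinates of
Corollary~\ref{cor:split} this equation reads $f(\xi,S',\tau)v'=1$. Hence
$\hX\times U\cong f^{-1}(U)$.

As in the proof of Proposition~\ref{prop:point}, the map
$(S,\tau)\mapsto S_1\cdots S_m\tau n$ is a gallery chart with core $\tau n$. Its
weight is $\dim\bS+\dim T_n=\dim\cA_p-2N$. By Lemma~\ref{lem:prod} and
Propositions~\ref{prop:handle} and~\ref{prop:point}, the map $f$ is paved in
weight $2g\dim G+\sum_j\dim\cA_j-2N=d+2r+2N$.
\end{proof}

\subsection{The rank of the torus equation}

\begin{lemma}\label{lem:rank}
Apply Lemma~\ref{lem:fold} to a chart of $f$. If $\delta^{-1}(1)$ is nonempty,
then the image of $\delta$ has dimension $r$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the group of characters $\chi$ of $T$ for which
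$\chi\circ\delta$ is constant. Let $M\supset T$ be the Levi subgroup whose
coroots are those annihilated by $\Lambda$. Every $\chi\in\Lambda$ extends to
$M$, and every element of $N_G(T)$ which fixes $\Lambda$ pointwise lies in $M$.
By Lemma~\ref{lem:fold}(2), the roots of the folds are roots of $M$. By
Lemma~\ref{lem:fold}(3),
\begin{equation}\label{eq:dn}
\delta\in[M,M]\,\nu.
\end{equation}
Thus $\nu$ takes values in $M$, and $\chi\circ\nu$ is constant for
$\chi\in\Lambda$.

We show, from left to right, that all the elements in \eqref{eq:core} lie in
$M$. Suppose this is known for the factors preceding $[\bar a,\bar b]$, where
$\bar a\in T\dot x$ and $\bar b\in T\dot y$. For $s,s'\in T$ we have
\[
[s\bar a,s'\bar b]=\frac{s}{(xyx^{-1})(s)}\cdot\frac{x(s')}{[x,y](s')}
\cdot[\bar a,\bar b].
\]
Constancy of $\chi\circ\nu$ gives $xyx^{-1}\chi=\chi$ and
$x^{-1}\chi=[x,y]^{-1}\chi$ for all $\chi\in\Lambda$. By Lemma~\ref{lem:comm},
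$x$ and $y$ fix $\Lambda$ pointwise, so $\bar a,\bar b\in M$. Similarly, varying
$\tau_j$ shows that $\Lambda$ is trivial on $T_{n'_j}$. This says that $n'_j$
fixes $\Lambda$ pointwise, so $n'_j\in M$ and $T_{n'_j}\subset[M,M]$.

If $\delta$ takes the value $1$, then \eqref{eq:core} and \eqref{eq:dn} now give
$n'_1\cdots n'_p\in[M,M]$. By genericity $M=G$, so $\Lambda$ consists of
characters of $G$. Conversely, every character of $G$ lies in $\Lambda$, by the
same two equations. Hence $\Lambda$ has corank $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cells}]
The first assertion is \eqref{eq:hat} together with
Proposition~\ref{prop:smooth}. By Proposition~\ref{prop:relax} and
Lemma~\ref{lem:fold}, the variety $\hX\times U\cong\hX\times\A^N$ has a
filtrable partition into pieces $\delta^{-1}(1)\times\A^b$. By
Lemma~\ref{lem:rank}, a nonempty $\delta^{-1}(1)$ is a finite disjoint union of
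translates of a torus of dimension $\dim\TT+F-r=d+r+2N-2b$. Putting $c=b-N$, we
obtain cells $\Gm^{\,d+r-2c}\times\A^{N+c}$. Such a cell has codimension $c$ in
$\hX\times\A^N$, so $c\geq0$.
\end{proof}

\begin{example}
Take $G=\mathrm{SL}_2$, $g=0$, $p=1$, and $Q=Az^{-5/2}$ with $A\neq0$. This is
the case of the first Painlev\'e equation, and $d=2$. There are three closed
positively folded galleries of type $(s,s,s,s,s)$. One has three folds and gives
the open cell $\Gm^3\times\A^1$. The other two have one fold each and give cells
$\Gm\times\A^2$.
\end{example}

\section{The homotopy type of the boundary complex}\label{sec:sphere}

We now prove Theorem~\ref{main}. Put $\overline T=T/Z(G)$. All
$\overline T$-orbits in $\hX$ have dimension $r$, so they are closed and they
are the fibers of $\hX\to X$. In particular $X$ has pure dimension $d$. Fix a
connected component $X_0$ of $X$, and let $\hX_0$ be its preimage. Then $\hX_0$
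is smooth and connected, so $X_0$ is irreducible. The variety
$Y=\hX_0\times\A^N$ is a union of cells from Theorem~\ref{cells}. Exactly one of
these is open, and it is the only one with $c=0$.

\subsection{Cohomology}

\begin{prop}\label{prop:hat}
The complex $\DB\hX_0$ has the integral cohomology of $S^{d+r-1}$, and
$\pi_1(\hX_0)$ is abelian.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:GS}(2), a cell satisfies
\[ E^{i,2N}(\Gm^{\,d+r-2c}\times\A^{N+c})\cong E^{i,-2c}(\Gm^{\,d+r-2c}), \]
and this vanishes for $c>0$. By the long exact sequences, $E^{i,2N}(Y)$ agrees
with the group of the open cell. Therefore
\[ E^{i,0}(\hX_0)\cong E^{i,2N}(Y)\cong E^{i,0}(\Gm^{\,d+r}). \]
Since $\DB\Gm^{\,d+r}\simeq S^{d+r-1}$, the first claim follows from
Theorem~\ref{thm:GS}(3). Since $Y$ is smooth, the fundamental group $\Z^{d+r}$
of the open cell surjects onto $\pi_1(Y)=\pi_1(\hX_0)$.
\end{proof}

Fix a resolution $X'\to X_0$ and a compactification $\overline X{}'$ of $X'$
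with simple normal crossings boundary $D$.

\begin{prop}\label{prop:join}
The complex $\DB\hX_0$ is homotopy equivalent to the $r$-fold suspension of
$\DB X_0$. Hence $\DB X_0$ has the integral cohomology of $S^{d-1}$.
\end{prop}

\begin{proof}
Only finitely many stabilizers occur on $\hX_0$. Let $\Gamma\subset\overline T$
be a finite subgroup containing all of them. We compute $\DB(\hX_0/\Gamma)$ in
two ways.

Choose a $\overline T$-equivariant smooth projective compactification $Z$ of
$\hX_0$ with simple normal crossings boundary $\partial Z$. Since $\overline T$
is connected, $\Gamma$ preserves every stratum of $\partial Z$. So the boundary
of the stack $[Z/\Gamma]$ has the same dual complex as $\partial Z$. Apply
Theorem~\ref{thm:Be} to this stack, and follow the reduced preimage of its
boundary. A root construction does not change the dual complex. A blow-up with
smooth normal crossings center leaves it unchanged, subdivides it, or attaches a
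cone which collapses back onto it \cite{St,Pa}; this description involves only
the incidences of the strata, and it is the same for stacks. The final coarse
space has the same boundary strata as the final stack, and it is a simple normal
crossings compactification of a resolution of $\hX_0/\Gamma$. Thus
$\DB(\hX_0/\Gamma)\simeq\DB\hX_0$.

On the other hand, $\overline T/\Gamma\cong\Gm^r$ acts freely on the affine
variety $\hX_0/\Gamma$. By Luna's slice theorem, $\hX_0/\Gamma\to X_0$ is a
principal bundle. Its pullback to $X'$ is a resolution of $\hX_0/\Gamma$, and is
associated with $r$ line bundles. Extend these to the smooth variety
$\overline X{}'$, and compactify each of them to a $\PP^1$-bundle. The boundary
of the resulting $(\PP^1)^r$-bundle consists of the preimage of $D$ and $r$
pairs of disjoint horizontal divisors. Its dual complex is the join of $\DB X_0$
with $r$ copies of $S^0$.
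\end{proof}

\subsection{The fundamental group}

Suspension loses the fundamental group, so this requires a separate argument.

\begin{prop}\label{prop:pi}
If $d\geq3$, then $\pi_1(\DB X_0)$ is abelian.
\end{prop}

\begin{proof}
Embed $X_0$ as a closed subvariety of an affine space, and let $\Omega$ be the
part of $X_0$ outside a large ball. Let $\widehat\Omega\subset\hX_0$ and
$\Omega'\subset X'$ be its preimages. By Theorem~\ref{thm:GM} and
Proposition~\ref{prop:hat}, the manifold $\widehat\Omega$ is connected and has
abelian fundamental group.

Choose a dense Zariski open subset $X^\circ\subset X_0$ over which $X'\to X_0$
is an isomorphism and $\hX_0\to X_0$ is a fiber bundle. Choose a proper
birational morphism $\hX'\to\hX_0$ from a smooth variety, an isomorphism over
$X^\circ$, such that the induced map $\hX'\to X'$ is a morphism. Let
$\widehat\Omega'\subset\hX'$ be the preimage of $\Omega$. A proper modification
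of complex manifolds preserves the fundamental group, so
$\pi_1(\widehat\Omega')$ is abelian.

Put $\Omega^\circ=\Omega\cap X^\circ$, with preimage
$\widehat\Omega^\circ\subset\hX_0$. Both maps in
\[ \pi_1(\widehat\Omega^\circ)\to\pi_1(\Omega^\circ)\to\pi_1(\Omega') \]
are surjective. The first comes from a bundle with connected fibers, and the
second from the complement of a proper analytic subset of a connected manifold.
The composite factors through $\pi_1(\widehat\Omega')$, so $\pi_1(\Omega')$ is
abelian.

The divisor $D$ is connected by Proposition~\ref{prop:join}. If the ball is
large enough, then the open set $\Omega'\cup D$ is contained in a neighborhood
of $D$ which retracts onto $D$. This gives surjections
\[ \pi_1(\Omega')\to\pi_1(\Omega'\cup D)\to\pi_1(D)\to\pi_1(\DB X_0). \]
The last one is induced by the natural map from $D$ to its dual complex, and is
surjective because the components of $D$ are connected.
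\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The finite complex $\DB X_0$ has dimension at most $d-1$. By
Proposition~\ref{prop:join} it has the integral cohomology, and hence the
integral homology, of $S^{d-1}$. For $d\leq2$ this determines its homotopy type,
with $S^{-1}$ understood to be empty. For $d\geq3$ its first homology vanishes,
so it is simply connected by Proposition~\ref{prop:pi}. The theorems of Hurewicz
and Whitehead then give $\DB X_0\simeq S^{d-1}$.
\end{proof}

\end{document}
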